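\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\wBun}{\widetilde{\Bun}}
\newcommand{\Coh}{\on{Coh}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\Sh}{\on{Sh}}
\newcommand{\Eis}{\on{Eis}}
\newcommand{\CT}{\on{CT}}
\newcommand{\Av}{\on{Av}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}
\newcommand{\h}{\mathsf h}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\cu}{\check{\mathfrak u}}

\begin{document}

\title{Perversity of geometric Eisenstein series}
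\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation}

\subsubsection{}
Let $X$ be a smooth projective curve over $\FF_q$, let $G$ be a split reductive group, and let $P$ be a parabolic subgroup with Levi quotient $M$. In \cite{BG1}, Braverman and Gaitsgory used Drinfeld's compactification $\wBun_P$ to lift the Eisenstein series operator to a functor
$$\Eis:\Sh(\Bun_M)\to\Sh(\Bun_G).$$
They proved that it commutes with Verdier duality and with the Hecke functors, and they made two conjectures about it.

The first \cite[Conjecture 2.1.10]{BG1} concerns the Borel subgroup. It says that $\Eis$ takes a regular perverse sheaf to a perverse sheaf, and an irreducible one to an irreducible one. The fibers of $\wBun_B\to\Bun_G$ have arbitrarily large dimension, so this is a global vanishing statement.

The second \cite[Remark after Corollary 2.3.5]{BG1} concerns $GL(n)$ and an arbitrary $P$. It says that on ``good'' perverse sheaves $\Eis$ agrees with Laumon's earlier construction \cite{La2}, once the sheaf has been extended to the stack of coherent sheaves by intermediate extension.

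In this paper we settle both conjectures, and we treat the first one for all parabolic subgroups.

\subsubsection{}
Let us recall what was known. For Hecke eigensheaves on $\Bun_T$, perversity was proved in \cite[Theorems 1.5 and 10.2]{BG2}, following an idea of Drinfeld. Irreducibility was proved there for strongly regular eigenvalues. For $P=B$, the comparison with Laumon's construction follows from Kuznetsov's smallness theorem \cite{Ku}. The structure of the parabolic functors is studied further in \cite{FH}, and an analog of \cite{BG1} for the Fargues--Fontaine curve in \cite{Ha}.

The geometric Langlands equivalence is now available in positive characteristic, outside a few small primes \cite{GR,OA2}. However, it describes only the sheaves with nilpotent singular support. The two conjectures make no assumption on the singular support.

\subsection{Survey of the main results}

\subsubsection{}
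We define regular complexes on $\Bun_M$ for every Levi subgroup $M$, and a complementary class of \emph{negligible} perverse sheaves. The results are as follows.

\begin{enumerate}
\item The constant term of \emph{any} perverse sheaf on $\Bun_G$ has only negligible cohomology in positive degrees (Theorem \ref{ct}).

\item For every parabolic, $\Eis$ is t-exact on regular complexes (Theorem \ref{exact}). No purity or Hecke property is assumed. In particular, the perversity assertion of the first conjecture is true.

\item For an irreducible regular cuspidal $S$, the dimension of the endomorphism algebra of $\Eis(S)$ is the order of the stabilizer of $S$ in the relative Weyl group (Theorem \ref{hom}). So the irreducibility assertion holds exactly when this stabilizer is trivial. As stated in \cite{BG1}, it fails already for $SL(2)$ and $GL(2)$.

\item The second conjecture is true (Theorem \ref{laumon}).
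\end{enumerate}

\subsubsection{}
The first three results are deduced from the $L^2$-theory of Eisenstein series. The perverse degrees of a pure complex can be read off from the growth of the $L^2$-norms of its trace functions over the fields $\FF_{q^n}$. By Langlands' spectral decomposition, the constant term operator is bounded, uniformly in $n$, after projection to the tempered regular part of the spectrum of $M$.

This projection does not come from a functor. We show that it can be approximated by a combination of Hecke functors, with an error on the remaining spectrum smaller than any given power of $q^{-n}$. To leading order the approximation fixes every irreducible perverse sheaf that is not negligible. This is what turns a bound on part of the spectrum into a statement about individual constituents.

The use of norms of trace functions to detect perversity and irreducibility goes back to Deligne and Katz \cite{Ka}. On commutative groups it was combined with the Plancherel formula by Weissauer \cite{We} and by Forey, Fres\'an and Kowalski \cite{FFK}, and the word ``negligible'' is borrowed from that subject. The principle that Hecke functors become exact on a quotient category is due to Gaitsgory \cite{Ga}; see also \cite{FR}.

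\subsubsection{}
Let us state the limits of these results. They give no new case of the Langlands correspondence itself. The method applies only to Weil sheaves over finite fields. For $M\ne T$, our notion of regularity includes a temperedness condition.

For general $M$, results (1)--(3) use the recent Ramanujan--Arthur theorem, quoted as Theorem \ref{RA}. In small characteristic our only reference for it is the preprint \cite{OA1}. It is not needed for either of the two conjectures of \cite{BG1}.

\subsection{Contents}
Section 1 contains the definitions and the statements. In Section 2 we construct the approximate projector and derive a criterion for negligibility. Section 3 proves the exactness theorems, and Section 4 computes morphisms between Eisenstein series. Section 5, which is independent of Sections 2--4, treats Laumon's construction.

\subsection{Conventions}

\subsubsection{}
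The curve $X$ is geometrically connected, of genus $g$, with canonical bundle $\Omega$. We freely replace $\FF_q$ by a finite extension, and we fix $x_0\in X(\FF_q)$. As in \cite{BG1}, the derived group of $G$ is simply connected. We write $\cu(P)$ for the nilpotent radical of the dual parabolic subalgebra. References to \cite{BG1} use the numbering of the arXiv version.

\subsubsection{}
The objects of $\Sh(\mathcal Y)$ are complexes of $\overline{\mathbb Q}_\ell$-adic Weil sheaves which are bounded and constructible on each open substack of finite type. Such a complex \emph{has support of finite type} if it is extended by zero from one of these substacks. The symbols $h^i$ and $\Sh^{\le c}$ refer to the perverse t-structure, and $\{m\}$ means $[m](m/2)$. The spaces $\Hom$ are always taken over $\overline{\FF}_q$.

We fix an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$ and use it to define weights. Irreducible perverse sheaves are pure \cite{LL}. We use the decomposition theorem and the relative hard Lefschetz theorem \cite{BBD,Su} on open substacks of finite type, where pure complexes become direct sums of shifted simple perverse sheaves over $\overline{\FF}_q$.

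\section{Main results}

\subsection{Regular and negligible sheaves}

\subsubsection{}
For a representation $W$ of $\check M$, let
$$H_W:\Sh(\Bun_M)\to\Sh(\Bun_M\times X)$$
be the Hecke functor, normalized as in \cite[2.1.4]{BG1}. For $x\in X(\overline{\FF}_q)$, let $H_{W,x}$ be its restriction to $\Bun_M\times x$, followed by $\{-1\}$. Put
$$V=\check{\mathfrak g}/\check{\mathfrak m},\qquad \Av=(\on{pr}_{\Bun_M})_!\circ H_V .$$
The representation $V$ is self-dual.

A \emph{word} is a composition, possibly empty, of functors $H_{W,x}$ and $\Av$. Words commute with each other and with $\DD$. They preserve purity and supports of finite type. Each word $\h$ has a two-sided adjoint $\h^\vee$, which is again a word. The restriction of $\h(S)$ to an open substack of finite type depends only on the restriction of $S$ to a larger such substack.

\subsubsection{}
We say that $S\in\Sh(\Bun_M)$ is \emph{Hecke-bounded by $c$} if it has support of finite type and $\h(S)\in\Sh^{\le c}$ for every word $\h$. We call $S$ \emph{regular} if both $S$ and $\DD S$ are Hecke-bounded by some $c$.

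For a coroot $\alpha$, let $\mathfrak f^\alpha:\Bun_T\to\Bun_{T/\alpha(\mathbb G_m)}$ be the projection. In \cite[2.1.7]{BG1}, a complex $S$ on $\Bun_T$ is called regular if $\mathfrak f^\alpha_!S=0$ for all $\alpha$. The next lemma is proved in Sect.~\ref{principal}.

\begin{lem}\label{torus}
A complex which is supported on finitely many components of $\Bun_T$, and is regular in the sense of \cite{BG1}, is regular in our sense.
\end{lem}

For general $M$, examples come from bounded Hecke eigensheaves whose eigenvalue $\sigma$ satisfies $H^0(\overline X,V_\sigma)=0$. The restriction of such a sheaf to a component is regular, provided that it and its dual have support of finite type.

\subsubsection{}
A simple perverse sheaf $K$ on $\Bun_M\otimes\overline{\FF}_q$ is \emph{negligible} if there is an irreducible perverse Weil sheaf $K_0$ with the following property: for arbitrarily large $|a|$ there is a word $\h$ such that $K$ is a constituent of $h^a(\h K_0)$. A perverse sheaf is negligible if all its geometric constituents are.

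\begin{lem}\label{formal}
\emph{(a)} If $K$ is negligible, then so are $\DD K$ and all the $h^i(\h K)$.

\emph{(b)} Let $K$ be irreducible. If a twist of $K$ is a constituent of $h^a(\h K)$ for some word $\h$ and some $a\ne0$, then $K$ is negligible.

\emph{(c)} If $S$ is Hecke-bounded and $K$ is negligible, then $\Hom(S,K[i])=0$ for all $i$.
\end{lem}

\begin{proof}
By the decomposition theorem, a constituent of $h^a(\h K_0)$, placed in degree $a$, is a direct summand of $\h K_0$. By hard Lefschetz it also occurs in degree $-a$. This gives (a). In (b), it shows that $K$ occurs in $\h^mK$ in degree $ma$ for every $m$.

For (c), we work on an open substack of finite type from which $S$ is extended by zero, and we may assume that $K$ is simple. Choose $\h$ so that $K[a]$ is a summand of $\h K_0$ with $a\gg0$. Then $\Hom(S,K[i])$ is a summand of $\Hom(\h^\vee S,K_0[i-a])$. This vanishes as soon as $a-i$ exceeds the bound for $S$.
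\end{proof}

\subsection{Exactness}

\subsubsection{}
Let $\mathfrak p:\Bun_P\to\Bun_G$ and $\mathfrak q:\Bun_P\to\Bun_M$ be the projections, and let $\widetilde{\mathfrak p},\widetilde{\mathfrak q}$ be their extensions to $\wBun_P$. Let $d$ be the locally constant relative dimension of the smooth map $\mathfrak q$. Put
\begin{gather*}
\Eis(S)=\widetilde{\mathfrak p}_!(\IC_{\wBun_P}\otimes\,\widetilde{\mathfrak q}^*S)\{-\dim\Bun_M\},\\
\Eis_!=\mathfrak p_!\mathfrak q^*\{d\},\qquad
\CT_!=\mathfrak q_!\mathfrak p^*\{d\},\qquad
\CT_*=\DD\circ\CT_!\circ\DD .
\end{gather*}
The functor $\CT_*$ is right adjoint to $\Eis_!$. The functor $\Eis$ commutes with $\DD$ and preserves purity \cite[Theorem 2.3.2]{BG1}.

\begin{thm}\label{ct}
For every perverse sheaf $N$ on $\Bun_G$ and every $i>0$, the perverse sheaves $h^i(\CT_!N)$ and $h^{-i}(\CT_*N)$ are negligible.
\end{thm}

\begin{thm}\label{exact}
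Let $S$ be a regular complex on $\Bun_M$. If $S$ lies in $\Sh^{\le0}$ \emph{(}resp., $\Sh^{\ge0}$\emph{)}, then so does $\Eis(S)$. In particular, $\Eis$ takes regular perverse sheaves to perverse sheaves.
\end{thm}

Applied to one component at a time, Theorem \ref{exact} and Lemma \ref{torus} prove the first assertion of \cite[Conjecture 2.1.10]{BG1}.

\subsection{Irreducibility}

\subsubsection{}
Regard $M$ as a subgroup of $G$, and put $\mathsf W(M)=N_G(M)/M$. Let $\rho_P$ be half the sum of the coroots that occur in $\cu(P)$. For $w\in\mathsf W(M)$, the difference $w\rho_P-\rho_P$ is a cocharacter of the center of $M$. We let $\mathsf W(M)$ act on $\Bun_M$ by
$$w\cdot\mathcal F=\mathcal F^w\otimes\Omega^{w\rho_P-\rho_P},$$
and on sheaves by direct image. For $M=T$ this is the action of \cite[2.1.7]{BG1}.

A complex on $\Bun_M$ is \emph{cuspidal} if it is killed by $\CT_!$ for all proper parabolic subgroups of $M$. For $M=T$ this condition is empty.

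\begin{thm}\label{hom}
Let $S$ and $S'$ be irreducible, regular, cuspidal perverse sheaves on $\Bun_M$. Then $\Eis(S)$ and $\Eis(S')$ are geometrically semisimple perverse sheaves, and
$$\dim\Hom(\Eis(S),\Eis(S'))=\sum_{w\in\mathsf W(M)}\dim\Hom(w\cdot S,S').$$
\end{thm}

\begin{cor}
Suppose moreover that $S$ is geometrically irreducible. Then $\Eis(S)$ is geometrically irreducible if and only if $w\cdot S\not\simeq S$ over $\overline{\FF}_q$ for all $w\neq1$.
\end{cor}

\subsubsection{Counterexamples}
Let $g\ge1$ and let $q$ be odd. For $G=SL(2)$, the non-trivial element $w$ acts on line bundles by $\mathcal L\mapsto\mathcal L^{-1}\otimes\Omega^{-1}$. It preserves the component of degree $1-g$. Let $\chi$ be a rank one local system on this component, geometrically of order two, and put $S=\chi[g-1]$. Then $S$ is regular and $w\cdot S\simeq S$. Hence $\Eis(S)$ is geometrically a sum of two non-isomorphic simple sheaves. Both are defined over a finite extension of $\FF_q$, so the second assertion of \cite[Conjecture 2.1.10]{BG1} fails.

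For $G=GL(2)$, take the closed substack of pairs $(\mathcal L_1,\mathcal L_2)$ with $\deg\mathcal L_1=1-g$ and $\mathcal L_1\otimes\mathcal L_2\simeq\mathcal O$. The sheaf $\chi(\mathcal L_1)$ on it, shifted to be perverse, is again irreducible, regular and $w$-invariant.

\subsection{Laumon's Eisenstein series}

\subsubsection{}
Let $G=GL(n)$ and $M=GL(n_1)\times\dots\times GL(n_k)$. Let $\Coh_r$ be the stack of coherent sheaves of generic rank $r$, put $\Coh_M=\prod\Coh_{n_i}$, and let $j:\Bun_M\to\Coh_M$ be the open embedding.

Let $\Fl=\Fl_{n_1,\dots,n_k}$ classify chains of vector bundles $0=E_0\subset E_1\subset\dots\subset E_k$, the inclusions being maps of coherent sheaves, such that $E_i/E_{i-1}$ has generic rank $n_i$. The successive quotients define a smooth map $\mathsf q:\Fl\to\Coh_M$, and $E_k$ defines a map $\mathsf p:\Fl\to\Bun_G$. The restriction to $\Bun_G$ of Laumon's functor is
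$$\Eis^L=\mathsf p_!\mathsf q^*\{\dim\mathsf q\}.$$

Following \cite[2.3.3]{BG1}, a perverse sheaf $S$ on $\Bun_M$ is \emph{good} if all the iterated transforms $H_{W_N}\cdots H_{W_1}(S)$ are perverse on $\Bun_M\times X^N$.

\begin{thm}\label{laumon}
For every good perverse sheaf $S$ on $\Bun_M$ there is a canonical isomorphism $\Eis^L(j_{!*}S)\simeq\Eis(S)$.
\end{thm}

\section{Trace functions and the automorphic spectrum}

Throughout Sections 2--4 we write $Q=q^n$. All estimates are for $n\to\infty$, with constants independent of $n$.

\subsection{Weights and norms}

\subsubsection{}
A complex $C$ has a trace function $f_C$ on $\FF_Q$-points. It also has a \emph{class} $[C]=\sum n_K[K]$, a locally finite integral combination of irreducible perverse sheaves. Words act on classes, and every class $\xi$ has a trace function $f_\xi$. For an open substack $\U$ of $\Bun_M$ or $\Bun_G$, put
$$\langle f,f'\rangle_\U=\sum_{y\in\U(\FF_Q)}\frac{f(y)\overline{f'(y)}}{|\on{Aut}(y)|}.$$
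We omit $\U$ when it is the whole stack.

\begin{lem}\label{norms}
Let $\U$ be of finite type.

\emph{(a)} If $K,K'$ are perverse and pure of weight $0$, then
$$\langle f_K,f_{K'}\rangle_\U=\Tr(\Fr^n,\Hom_\U(K,K')^*)+O(Q^{-1/2}),$$
and the eigenvalues of $\Fr$ on this space have absolute value $1$.

\emph{(b)} Let $\xi=\sum n_K[K]$ be a non-zero class on $\U$, and let $v$ be the largest weight of a $K$ with $n_K\ne0$. Then the sequence $Q^{-v}\|f_\xi\|_\U^2$ is bounded. Its Ces\`aro mean is the sum of the $n_K^2$ over the $K$ of weight $v$.
\end{lem}

\begin{proof}
Part (a) is the orthogonality relation of \cite[Chapter 1]{Ka}, and the proof is the same for our quotient stacks. One has $\overline{f_{K'}}=f_{\DD K'}$. The group $H^i_c(\U,K\otimes\DD K')$ has weights $\le i$ and is dual to $\Hom_\U(K,K'[-i])$, so it vanishes for $i>0$. One then applies the trace formula.

For irreducible $K,K'$, the eigenvalue $1$ occurs in (a) once if $K\simeq K'$, and not at all otherwise. This gives (b).
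\end{proof}

\subsection{The spectrum}

\subsubsection{}
We recall some classical facts from \cite{MW}. We use $\Eis_!$ and $\CT_!$ also for the corresponding operators on functions, which are adjoint to each other. Cohomological shifts introduce signs that depend only on the connected components involved. We remove them by multiplying trace functions by a sign on each component.

Let $L$ be a standard Levi subgroup of $M$. Let $\phi$ be an unramified Hecke eigenform in the discrete spectrum of $L$, with unitary central character. The torus $Z(\check L)$ is the group of characters of $\pi_0(\Bun_L)$, so we can twist $\phi$ by $t\in Z(\check L)$. The Eisenstein series $E^M(\phi t)$ is the rational continuation in $t$ of the image of $\phi t$ under the operator $\Eis_!$ from $L$ to $M$.

The space $L^2(\Bun_M(\FF_Q))$ is a direct integral over the pairs $(L,\phi)$, which we call \emph{points of the spectrum}. For finitely supported $f$ one has
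\begin{equation}\label{planch}
\|f\|^2=\sum_Lc_L\int|\langle f,E^M(\phi)\rangle|^2\,d\phi,\qquad |\mathsf W|^{-1}\le c_L\le1
\end{equation}
by \cite[VI.2]{MW}. Here $\mathsf W$ is the Weyl group of $G$, and $d\phi$ is the Plancherel measure of the part of $L^2(\Bun_L(\FF_Q))$ which is discrete modulo the center. No power of $Q$ enters $c_L$, because with our normalization the identity term of $\CT_!\circ\Eis_!$ is the identity operator. The same formula holds for $G$.

\subsubsection{}
Suppose that $\phi$ is cuspidal. By \cite{VL}, its Satake parameters are the Frobenius classes of a semisimple Weil $\check L$-local system $\sigma$ on $X\otimes\FF_Q$. For a representation $W$ we write
$$L(W_\sigma,z)=\prod_i\det(1-z\Fr_Q,H^i(\overline X,W_\sigma))^{(-1)^{i+1}}.$$
The poles of $E^G(\phi t)$ are among those of its constant terms \cite[IV.1]{MW}. These are given by the Gindikin--Karpelevich formula
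\begin{equation}\label{GK}
\mathsf M(w)(\phi t)=Q^{(1-g)\dim W}\,\frac{L(W_{\sigma t},1)}{L(W_{\sigma t},Q^{-1})}\;w(\phi t).
\end{equation}
Here $W\subset\check{\mathfrak g}$ is the sum of the positive root spaces made negative by $w$. We choose conventions so that the series converge when $t$ acts on such $W$ with small eigenvalues.

We also need the following form of the Ramanujan--Arthur theorem.

\begin{thm}[\cite{GLR,OA1}]\label{RA}
For cuspidal $\phi$ with unitary central character, there is an $\mathfrak{sl}_2$-triple in $\on{Lie}(\check L)$ such that, for every $W$, the weights of $W_\sigma$ are the eigenvalues on $W$ of the semisimple element of the triple.
\end{thm}

For tori this is trivial, and for products of general linear groups it is contained in \cite{LL}. It is proved in \cite{GLR} in the characteristics where the geometric Langlands equivalence is known. In \cite[Theorem 1.1]{OA1} it is proved for split semisimple groups, in any characteristic and at any level. The reductive case follows from the latter by restricting a translate of $\phi$ to the derived group.

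\begin{lem}\label{finite}
The Satake parameters of every point of the spectrum come from a semisimple Weil $\check M$-local system $\sigma$. For fixed $W$, the weights of $W_\sigma$ lie in a finite set independent of the point and of $n$. If $\sigma$ is pure of weight $0$, then $\phi$ is cuspidal.
\end{lem}

\begin{proof}
It remains to consider non-cuspidal $\phi$. Such forms are spanned by iterated residues of series $E^L(\phi_0t)$, where $\phi_0$ is a cusp form with unitary central character on a proper Levi subgroup $L_0\subset L$ \cite[V.3, VI.2]{MW}. The residues are taken at non-unitary points $t$ which are, modulo $Z(\check L)$, isolated points of an intersection of polar divisors. We take $\sigma=\sigma_0t$.

By \eqref{GK}, Theorem \ref{RA} and \cite{De}, each polar divisor lies in a set $|\alpha(t)|=Q^{m/2}$, where $\alpha$ is a root of $\check L$ and $m$ is a bounded integer. Since the central character of $\phi$ is unitary, $\log_Q|t|$ takes only finitely many values. Finally, some character of $\check L_0$ has absolute value different from $1$ on $t$, so $\sigma$ is not pure of weight $0$.
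\end{proof}

\subsubsection{}\label{generic}
A point of the spectrum is \emph{generic} if $\sigma$ is pure of weight $0$ and $H^2(\overline X,V_\sigma)=0$. By duality, $H^0(\overline X,V_\sigma)$ then vanishes too. Let $f\mapsto f^{\gen}$ be the orthogonal projection of $L^2(\Bun_M(\FF_Q))$ to the generic part. Genericity is invariant under unitary twists by $Z(\check M)$, so this projection respects the components of $\Bun_M$.

Up to sign, $H_{W,x}$ and $\Av$ act at a point of the spectrum by
$$\Tr(\Fr_x,W_\sigma)\qquad\text{and}\qquad Q^{-1/2}\Tr(\Fr_Q,R\Gamma(\overline X,V_\sigma)).$$
Hence, by \cite{De}, each word is bounded on the generic part.

The symmetric group $S_k$ acts on $\Av^k$ through the commutativity constraint for Hecke functors, cf.\ \cite{FGV}. Its isotypic summands act by the traces of the Schur functors of $R\Gamma(\overline X,V_\sigma)\{1\}$. In particular, one summand $\Av^{(k)}$ acts by $\pm Q^{-k/2}\ell_k$, where $\ell_k$ is the coefficient of $z^k$ in $L(V_\sigma,z)^{-1}$. The number $\ell_k$ is real, because $V$ is self-dual and the spectrum is unitary.

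\subsection{An approximate projector}

\begin{prop}\label{projector}
For every $A>0$ there is a finite expression
$$e=1+\sum_i n_i\,Q^{-c_i}\,\h_i,$$
independent of $n$, with $n_i\in\mathbb Z$, $c_i>0$ and each $\h_i$ a direct summand of a word, such that $e$ acts by $1+o(1)$ on the generic spectrum and by $O(Q^{-A})$ on the rest. Both estimates are uniform.
\end{prop}

\begin{proof}
Fix a faithful self-dual representation $W$ of $\check M$. We attach a \emph{type} $(\lambda,k)$ to each point of the spectrum.

If $\sigma$ is not pure of weight $0$, the largest absolute value of an eigenvalue of $\Fr_{x_0}$ on $W_\sigma$ is $Q^\lambda$ with $\lambda>0$. We let $k$ be the number of eigenvalues of this absolute value. If $\sigma$ is pure of weight $0$, we put $\lambda=0$ and $k=\dim H^2(\overline X,V_\sigma)$.

By Lemma \ref{finite}, the types lie in a finite set independent of $n$. Order it lexicographically. The generic points are those of the smallest type $(0,0)$. For any other type $\tau=(\lambda,k)$ put
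$$D_\tau=\begin{cases}
Q^{-2k\lambda}\,H_{\Lambda^kW^*,x_0}\circ H_{\Lambda^kW,x_0}&\text{if }\lambda>0,\\
Q^{-k}\,\Av^{(k)}\circ\Av^{(k)}&\text{if }\lambda=0.
\end{cases}$$
Its eigenvalue is $Q^{-2k\lambda}|\Tr(\Fr_{x_0},\Lambda^kW_\sigma)|^2$ in the first case and $Q^{-2k}\ell_k^2$ in the second.

At a point of type $\tau$, the number being squared has exactly one term of maximal size. In the first case it is the product of the $k$ largest eigenvalues. In the second it is $\pm\det(\Fr_Q,H^2)$. At a point of smaller type, all terms are smaller than this by a fixed power of $Q$. So there are $\delta,B>0$ such that
\begin{equation}\label{Dtau}
D_\tau=\begin{cases}
O(Q^{-\delta})&\text{on types }<\tau,\\
1+O(Q^{-\delta})&\text{on type }\tau,\\
O(Q^{B})&\text{on types }>\tau.
\end{cases}
\end{equation}

Choose positive integers $m_\tau$, in increasing order of $\tau$, with
$$\delta m_\tau\ge A+B\sum_{\tau'<\tau}m_{\tau'},$$
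and put $e=\prod_\tau(1-D_\tau)^{m_\tau}$. On the generic spectrum every factor is $1+o(1)$. On type $\tau$, the factors indexed by larger types are bounded, and the product of the others is $O(Q^{-A})$. Expanding the product gives an expression of the required form.
\end{proof}

We interpret $Q^{-c}$ as the twist of the Weil structure by $q^{-c}$. Then $e$ acts on classes, compatibly with trace functions.

\begin{prop}\label{leading}
Let $K$ be an irreducible perverse sheaf which is not negligible. Then $e[K]-[K]$ involves only sheaves of weight smaller than that of $K$.
\end{prop}

\begin{proof}
We may assume that $K$ has weight $0$. Then $h^a(\h_iK)$ is pure of weight $a$. So $K$ can appear in $Q^{-c_i}\h_i[K]$ only through the degree $a=2c_i>0$, and Lemma \ref{formal}(b) excludes this. Thus $K$ has coefficient $1$ in $e[K]$.

Let $\U$ be an open substack of finite type on which $K$ is non-zero. The function $(ef_K)|_\U$ depends only on the restriction of $f_K$ to a larger substack $\U'$ of finite type, independent of $n$. The operator norm of $e$ is at most $1+o(1)$, so
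$$\|ef_K\|_\U^2\le(1+o(1))\,\|f_K\|^2_{\U'}.$$
By Lemma \ref{norms}(b), the right-hand side is bounded and has mean $1$. By the same lemma, $e[K]|_\U$ has weights $\le0$, and the squares of its coefficients in weight $0$ add up to at most $1$. Therefore $K$ is its only term of weight $0$.
\end{proof}

\subsection{A criterion for negligibility}

\begin{prop}\label{criterion}
Let $C\in\Sh(\Bun_M)$ have support of finite type, and suppose that $\|f_C^{\gen}\|$ is bounded. Let $\U$ be an open substack on which $C$ is pure of weight $0$. Then for $i>0$, every constituent of $h^i(C)$ which is non-zero on $\U$ is negligible.
\end{prop}

\begin{proof}
Write $[C]=\sum n_K[K]$. On $\U$ the sheaves $h^i(C)$ have distinct weights, so their constituents do not cancel in $[C]$. It therefore suffices to show that every non-negligible $K$ with $n_K\ne0$ has weight $\le0$.

The complex $C$ is the extension by zero of a bounded mixed complex. So the weights of its constituents are bounded above and lie in finitely many classes modulo $\mathbb Z$. Choose a non-negligible $K$ with $n_K\neq0$ whose weight $v$ is as large as possible.

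By Lemma \ref{formal}(a), $K$ does not occur in $e[K']$ for negligible $K'$. By Proposition \ref{leading}, it does not occur in $e[K']$ for non-negligible $K'\ne K$ of weight $\le v$, and it occurs once in $e[K]$. Hence its coefficient in $e[C]$ is $n_K\neq0$.

On the other hand, $\|f_C\|=O(Q^A)$ for some $A$. Take $e$ as in Proposition \ref{projector} for this $A$. Then
$$\|ef_C\|\le(1+o(1))\|f_C^{\gen}\|+O(Q^{-A})\|f_C\|$$
is bounded. By Lemma \ref{norms}(b), all terms of $e[C]$ have weight $\le0$. Thus $v\le0$.
\end{proof}

\begin{cor}\label{words}
For every perverse sheaf $K$, every word $\h$ and every $i>0$, the sheaf $h^i(\h K)$ is negligible.
\end{cor}

\begin{proof}
We may assume that $K$ is irreducible of weight $0$ and that $\h$ is defined over $\FF_q$. Fix $\U$ of finite type. Let $K'$ be the extension by zero of the restriction of $K$ to an open substack of finite type, so large that $\h K'=\h K$ on $\U$. The norms $\|f_{K'}\|$ are bounded, and $\h$ is bounded on the generic spectrum. So Proposition \ref{criterion} applies to $C=\h K'$.
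\end{proof}

\section{The exactness theorems}

\subsection{Proof of Theorem \ref{ct}}

We write $\CT_!^\mu$ for the restriction of the constant term to the component $\mu$ of $\Bun_M$.

\begin{prop}\label{bound}
For every finitely supported function $u$ on $\Bun_G(\FF_Q)$ and every $\mu$,
$$\|(\CT_!^\mu u)^{\gen}\|^2\le|\mathsf W|\cdot\|u\|^2 .$$
\end{prop}

\begin{proof}
The function $\CT_!^\mu u$ has finite support, since $\mathfrak p$ is of finite type on each component. Let $(L,\phi)$ be a generic point. Then $\phi$ is cuspidal by Lemma \ref{finite}. We exclude the set of measure zero of those $\phi$ at which one of the intertwining operators for $M$ has a pole.

Let $t\in Z(\check M)$ act on $\cu(P)$ with sufficiently small eigenvalues. Induction in stages gives
\begin{equation}\label{stages}
\sum_\mu\langle E^M(\phi),\CT_!^\mu u\rangle\,t^\mu=\langle E^G(\phi t),u\rangle .
\end{equation}
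We claim that the right-hand side is holomorphic on the domain $\mathcal D\subset Z(\check M)$ where all eigenvalues of $t$ on $\cu(P)$ have absolute value $<Q^{1/2}$.

Indeed, in \eqref{GK} write $W=W'\oplus W''$, with $W'\subset\check{\mathfrak m}$ and $W''\subset\cu(P)$. The factor coming from $W'$ does not depend on $t$. By genericity, $L(W''_{\sigma t},1)$ is a polynomial in $t$. The denominator $L(W''_{\sigma t},Q^{-1})$ is a product of terms $1-Q^{-1}\beta\,\alpha(t)$, where $|\beta|=Q^{1/2}$ and $\alpha(t)$ is an eigenvalue of $t$ on $\cu(P)$. It has no zero on $\mathcal D$, and the claim follows.

The domain $\mathcal D$ is connected, and it is stable under the compact subtorus of $Z(\check M)$, which it contains. So the Laurent expansion \eqref{stages} is valid on this subtorus. Therefore
$$|\langle E^M(\phi),\CT_!^\mu u\rangle|^2\le\int_{|t|=1}|\langle E^G(\phi t),u\rangle|^2\,dt,$$
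where $dt$ has total mass $1$. Integrate over the generic $\phi$ and sum over $L$. The measure $d\phi$ is invariant under unitary twists. Now apply \eqref{planch} for $M$ on the left and for $G$ on the right.
\end{proof}

\subsubsection{}
The functor $\CT_!$ preserves purity. Indeed, $\mathfrak q_!\mathfrak p^*$ is isomorphic to the functor $\mathfrak q^-_*(\mathfrak p^-)^!$ attached to the opposite parabolic. The former does not raise weights, and the latter does not lower them. This isomorphism is the main theorem of \cite{DG}. It is stated there for D-modules, but it is an instance of Braden's theorem on hyperbolic localization, which holds for $\ell$-adic sheaves \cite{Br,Ri}.

\begin{proof}[Proof of Theorem \ref{ct}]
We may assume that $N$ is irreducible of weight $0$. By duality it suffices to treat $\CT_!$.

Let $\U$ be an open substack of finite type in the component $\mu$. Choose an open substack of finite type in $\Bun_G$ which contains $\mathfrak p(\mathfrak q^{-1}\U)$, and let $N'$ be the extension by zero of the restriction of $N$ to it. The complex $C=\CT_!^\mu N'$ has support of finite type. On $\U$ it agrees with the pure complex $\CT_!N$. The norms $\|f_C^{\gen}\|$ are bounded by Proposition \ref{bound} and Lemma \ref{norms}. So Proposition \ref{criterion} applies.
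\end{proof}

\subsection{Proof of Theorem \ref{exact}}

\begin{lem}\label{zero}
If $S\in\Sh^{\le0}$ is Hecke-bounded, then it is Hecke-bounded by $0$.
\end{lem}

\begin{proof}
The complex $\h S$ is Hecke-bounded. Work on an open substack of finite type from which it is extended by zero, and let $a$ be its top degree there. If $a>0$, then $h^a(\h S)$ is negligible by Corollary \ref{words}. The non-zero map $\h S\to h^a(\h S)[-a]$ then contradicts Lemma \ref{formal}(c). Since extension by zero is right t-exact, $\h S\in\Sh^{\le0}$.
\end{proof}

\begin{lem}\label{open}
If $S$ is Hecke-bounded by $0$, then $\Eis_!(S)\in\Sh^{\le0}$.
\end{lem}

\begin{proof}
The complex $\Eis_!(S)$ has support of finite type. If the lemma fails, there is a non-zero map $\Eis_!(S)\to N[-a]$ with $N$ irreducible perverse and $a>0$. By adjunction we get a non-zero map $S\to\CT_*(N)[-a]$.

Since $S\in\Sh^{\le0}$, this map factors through the truncation of its target in degrees $\le0$. By Theorem \ref{ct}, all cohomology sheaves of that truncation are negligible. This contradicts Lemma \ref{formal}(c).
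\end{proof}

\subsubsection{}\label{stalks}
We now pass to the boundary of $\wBun_P$. Its strata are indexed by non-empty collections $\overline\theta=(\theta_1,\dots,\theta_N)$ of non-zero defects, placed at $N$ distinct points. A point of such a stratum is a $P$-bundle, together with a modification of the induced $M$-bundle at these points \cite[Proposition 6.2.5]{BG1}.

We use the description of $\IC_{\wBun_P}$ stated in \cite[Theorem 6.2.9]{BG1} and proved in \cite{BFGM}. After the points are ordered, its restriction to the stratum is the twisted product of $\IC_{\Bun_P}$ with the $N$ complexes
$$\bigoplus_{m\ge1}\mathcal S\big(\on{Sym}^m(\cu(P))_{\theta_i}\big)\{2m\},\qquad i=1,\dots,N .$$
Here $\mathcal S$ is the Satake equivalence for $M$, and the subscript denotes a weight space for $Z(\check M)$.

Let $\mathring X^N\subset X^N$ be the complement of the diagonals. By base change, the stratum contributes to $\Eis(S)$ a complex of the form $\Eis_!(S_{\overline\theta})$. Up to twist, $S_{\overline\theta}$ is a direct summand of a finite sum of complexes
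\begin{equation}\label{term}
R\Gamma_c\big(\mathring X^N,\ H_{W_N}\cdots H_{W_1}(S)\big)[2m-N].
\end{equation}
In this formula $W_i$ is a summand of $\on{Sym}^{m_i}V$ with $m_i\ge1$, and $m=\sum m_i$. The symbol $R\Gamma_c$ stands for the $!$-direct image to $\Bun_M$.

\begin{prop}\label{boundary}
If $S$ is Hecke-bounded by $0$, then the cone of $\Eis_!(S)\to\Eis(S)$ lies in $\Sh^{\le-1}$.
\end{prop}

\begin{proof}
The restrictions of $C=H_{W_N}\cdots H_{W_1}(S)$ to the fibers over closed points of $X^N$ lie in $\Sh^{\le-N}$. Hence its restriction over a subvariety $Z\subset X^N$ of dimension $r$ lies in $\Sh^{\le r-N}$, and
$$R\Gamma_c(Z,C)\in\Sh^{\le2r-N}.$$
If $m>N$, this puts \eqref{term} in degrees $\le2N-2m\le-2$.

If $m=N$, each $W_i$ is a summand of $V$. Then $R\Gamma(X^N,C)$ is a summand of $\Av^N(S)$, so it lies in $\Sh^{\le0}$. The union of the diagonals contributes a complex in $\Sh^{\le N-2}$. So $R\Gamma_c(\mathring X^N,C)\in\Sh^{\le N-1}$, and \eqref{term} lies in degrees $\le-1$.

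The same estimates hold with $\h S$ in place of $S$. Thus $S_{\overline\theta}$ is Hecke-bounded by $-1$, and $\Eis_!(S_{\overline\theta})\in\Sh^{\le-1}$ by Lemma \ref{open}. Only finitely many strata contribute over an open substack of finite type in $\Bun_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $S\in\Sh^{\le0}$ be regular. Lemmas \ref{zero} and \ref{open} and Proposition \ref{boundary} give $\Eis(S)\in\Sh^{\le0}$. The other assertion follows by applying this to $\DD S$, since $\Eis$ commutes with $\DD$.
\end{proof}

\subsection{The principal case}\label{principal}

\begin{proof}[Proof of Lemma \ref{torus}]
Let $\mathcal R$ be the class of complexes, supported on finitely many components, that are killed by all the $\mathfrak f^\alpha_!$. It is stable under words, by base change.

It is also stable under $\DD$. Indeed, on each component $\mathfrak f^\alpha$ is a proper map followed by a $\mathbb G_m$-gerbe. The $!$-direct image along such a gerbe kills no non-zero bounded complex. So the condition $\mathfrak f^\alpha_!S=0$ is the vanishing of a proper direct image.

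The functors $H_{W,x}$ are sums of translations, so they are t-exact. The functor $\Av$ is the sum over all coroots $\alpha$ of
$$\Av_\alpha(S)=\on{pr}_!\,m_\alpha^*S\{1\},$$
where $m_\alpha:\Bun_T\times X\to\Bun_T$ sends $(\mathcal F,x)$ to $\mathcal F(-\alpha\cdot x)$. It suffices to show that $\Av_\alpha(S)\in\Sh^{\le0}$ for $S\in\mathcal R\cap\Sh^{\le0}$.

A priori $\Av_\alpha(S)\in\Sh^{\le1}$. Suppose that its $h^1$ has a simple quotient $K$ over $\overline{\FF}_q$. By adjunction, $\on{pr}^*K[1]$ is a quotient of $m_\alpha^*h^0(S)[1]$. The map $m_\alpha$ is smooth with connected fibers. So $\on{pr}^*K\simeq m_\alpha^*K'$ for a simple quotient $K'$ of $h^0(S)$.

Let the Jacobian $J$ act on $\Bun_T$ through $\alpha$. Since $X$ generates $J$, all the translates of $K'$ are isomorphic to $K'$. The pull-back of $K'$ under the action map is simple up to shift, so it has the form $K'\boxtimes\chi$ for a rank one local system $\chi$ on $J$. The restriction of $\chi$ to $X$ is trivial, hence so is $\chi$.

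Thus $K'$ is $J$-equivariant. On its component it therefore has the form $(\mathfrak f^\alpha)^!K''$. Since $\mathfrak f^\alpha_!S=0$, we get $\Hom(S,K')=0$. This is a contradiction.
\end{proof}

\section{Morphisms between Eisenstein series}

In this section we prove Theorem \ref{hom}. We may assume that $S$ and $S'$ have weight $0$. Each of them is supported on one component. The sheaves $\Eis(S)$ and $\Eis(S')$ are pure, and they are perverse by Theorem \ref{exact}. So they are geometrically semisimple. Put $f=f_S$ and $f'=f_{S'}$.

\subsection{The inner product}

\begin{lem}\label{rapid}
For every $A$ one has $\|f-f^{\gen}\|=O(Q^{-A})$.
\end{lem}

\begin{proof}
Write $D_\tau=Q^{-c}\h$ with $c>0$, as in the proof of Proposition \ref{projector}. Apply Lemma \ref{zero} to $S$ and to $\DD S$. It shows that $\h^mS$ is a perverse sheaf of weight $0$ with support of finite type. So $\|D_\tau^mf\|=O(Q^{-cm})$ for each $m$. By \eqref{Dtau}, $D_\tau\ge1/2$ on the spectrum of type $\tau$ when $n$ is large. Hence the component of $f$ of type $\tau$ has norm $O(Q^{-cm})$ for each $m$.
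\end{proof}

\begin{prop}\label{inner}
Up to an overall sign independent of $n$,
$$\langle\Eis_!f,\Eis_!f'\rangle=\sum_{w\in\mathsf W(M)}\langle f_{w\cdot S},f'\rangle+O(Q^{-1/2}).$$
\end{prop}

\begin{proof}
The functions $f,f'$ are cuspidal and finitely supported. So the left-hand side equals $\sum_w\langle\mathsf M(w)f,f'\rangle$ by \cite[II.1.7, II.2.1]{MW}. Here $\mathsf M(w)$ is the power series expansion of \eqref{GK}, with $L=M$.

Only one coefficient of this series connects the components of $f$ and $f'$. On cusp forms it has norm $O(Q^B)$ for some $B$, by Theorem \ref{RA}. By Lemma \ref{rapid}, we may therefore replace $f$ by $f^{\gen}$. On the generic spectrum the series converges for unitary $t$, as in the proof of Proposition \ref{bound}. So there $\mathsf M(w)$ acts by the formula \eqref{GK} itself.

The functional equation and the product formula for unramified sheaves \cite{La1} give
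$$L(W_\sigma,1)=Q^{(g-1)\dim W}\cdot(\det W_\sigma)(\Omega)\cdot L(W^*_\sigma,Q^{-1}).$$
At a generic point, $L(W_\sigma,Q^{-1})$ and $L(W^*_\sigma,Q^{-1})$ are both $1+O(Q^{-1/2})$, uniformly. Thus the scalar in \eqref{GK} is $(\det W_\sigma)(\Omega)+O(Q^{-1/2})$.

The character $\det W$ of $\check M$ is the central cocharacter $\rho_P-w^{-1}\rho_P$ of $M$. So $(\det W_\sigma)(\Omega)$ is the eigenvalue of the translation by $\Omega^{\rho_P-w^{-1}\rho_P}$. This translation followed by $w$ is the twisted action of $w$. Since $\|f\|$ and $\|f'\|$ are bounded, the proposition follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{hom}}

Let $\U\subset\Bun_G$ be an open substack of finite type from which $\Eis_!(S)$ and $\Eis_!(S')$ are extended by zero. The cone of $\Eis_!(S)\to\Eis(S)$ has weights $\le0$, because it is a $!$-direct image of a $*$-restriction of a complex of weights $\le0$. By Lemma \ref{zero} and Proposition \ref{boundary}, it lies in $\Sh^{\le-1}$. So its constituents have weights $\le-1$, and
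$$\|f_{\Eis(S)}-f_{\Eis_!(S)}\|_\U=O(Q^{-1/2}).$$
The same holds for $S'$. Proposition \ref{inner} and Lemma \ref{norms}(a) now give
$$\Tr\big(\Fr^n,\Hom_\U(\Eis S,\Eis S')^*\big)=\pm\sum_w\Tr\big(\Fr^n,\Hom(w\cdot S,S')^*\big)+o(1).$$

All the eigenvalues have absolute value $1$. Let $n\to\infty$ along a sequence on which their $n$-th powers all tend to $1$. We obtain the required equality of dimensions over $\U$. It holds for every sufficiently large $\U$, and the restriction maps between the spaces $\Hom_\U$ are surjective by semisimplicity. So it holds over $\Bun_G$. \qed

\section{Comparison with Laumon's construction}

\subsection{Composing Eisenstein series}

\subsubsection{}
Let $P\subset R$ be parabolic subgroups of $G$ with Levi quotients $M\subset L$. Let $P(L)$ be the image of $P$ in $L$. Composition of Pl\"ucker data defines a proper map
$$\mathfrak k:Y=\wBun_R\times_{\Bun_L}\wBun_{P(L)}\longrightarrow\wBun_P,$$
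which is an isomorphism over $\Bun_P$. By \cite[Theorem 5.1.5 and Lemma 7.1.3]{BG1}, $\IC_Y$ is the tensor product of the pull-backs of the two intersection cohomology sheaves, suitably shifted. For $P=B$ the next statement is \cite[Theorems 7.1.6 and 2.3.10]{BG1}.

\begin{prop}\label{trans}
There is a canonical isomorphism $\mathfrak k_!\IC_Y\simeq\IC_{\wBun_P}$. Consequently $\Eis^G_M\simeq\Eis^G_L\circ\Eis^L_M$.
\end{prop}

\begin{proof}
The complex $\mathfrak k_!\IC_Y$ is pure of weight $0$, so no cancellation occurs in its class. Trace functions determine classes \cite[1.1.2]{La1}. It therefore suffices to compare the trace functions over each $\FF_Q$. The isomorphism is then the unique one extending the identity over $\Bun_P$.

Consider functions on triples consisting of a $G$-bundle, an $M$-bundle, and Pl\"ucker data at the generic point of $X$. The Hecke algebras of $G$ and of $M$ act on them. As in \cite[4.1]{BG1}, we use the operators $H^{\leftarrow}$ for $G$ and $H^{\rightarrow}$ for $M$. Let $\varphi_P$ be the trace function of $\IC_{\Bun_P}$, extended by zero. For a representation $W$ put
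$$\Lambda(W)=\prod_x\sum_{m\ge0}Q^{-m\deg x}\,H_{\on{Sym}^mW,\,x},$$
the product being over the closed points of $X\otimes\FF_Q$. By Sect.~\ref{stalks}, the trace function of $\IC_{\wBun_P}$ is $\Lambda(\cu(P))\varphi_P$. At each point this is a finite sum.

Write $*$ for summation over the intermediate $L$-bundle. The trace function of $\mathfrak k_!\IC_Y$ is
$$\big(\Lambda(\cu(R))\varphi_R\big)*\big(\Lambda(\cu(P(L)))\varphi_{P(L)}\big).$$
A Hecke operator for $L$ can be moved from the first factor to the second by changing the order of summation. On the second factor, the operator attached to $W$ acts as the operator for $M$ attached to $W|_{\check M}$ \cite[Corollary 4.1.7]{BG1}. Finally, $\varphi_R*\varphi_{P(L)}=\varphi_P$, and $\cu(P)\simeq\cu(R)\oplus\cu(P(L))$ as representations of $\check M$. So the displayed function equals $\Lambda(\cu(P))\varphi_P$.

The second assertion follows by base change and the projection formula.
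\end{proof}

\subsection{A kernel for the intermediate extension}

From now on $G=GL(n)$.

\subsubsection{}
Let $\Gamma_r$ be the stack of maps $F\to\E$ which are isomorphisms at the generic point of $X$, where $F\in\Coh_r$, $\E\in\Bun_r$ and $\deg F=\deg\E$. The locus where $F$ has no torsion is an open substack isomorphic to $\Bun_r$. Let $\I_r$ be the intermediate extension of $\IC_{\Bun_r}$ to $\Gamma_r$.

The projection $\Gamma_r\to\Coh_r$ is proper. To see this, present a family $F$, locally on the base, as the cokernel of a map of vector bundles $A\to B$. A point over $F$ is then a subsheaf $\E^\vee\subset B^\vee$, of given rank and degree, whose image in $A^\vee$ is zero. These form a closed subscheme of a Quot scheme.

\subsubsection{}\label{twostep}
Let $P_{m,r}\subset GL(m+r)$ be the maximal parabolic subgroup with Levi quotient $GL(m)\times GL(r)$. The stack
$$C_{m,r}=\Fl_{m,r}\times_{\Coh_r}\Gamma_r$$
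classifies generically exact complexes of vector bundles $E'\to E\to\E$, of ranks $m$, $m+r$, $r$, with $\deg E=\deg E'+\deg\E$.

The Pl\"ucker data for the standard representation and its dual define a map $\wBun_{P_{m,r}}\to C_{m,r}$. In each degree both stacks are proper over $\Bun_{m+r}$. The map is injective on geometric fibers over $\Bun_{m+r}$, since Pl\"ucker data are determined by their restriction to the generic point. So it is finite and radicial, and it is an isomorphism over $\Bun_{P_{m,r}}$.

The map $C_{m,r}\to\Gamma_r$ is smooth. Hence the pull-back of $\I_r$, suitably shifted, is the direct image of $\IC_{\wBun_{P_{m,r}}}$.

Fix the degree of $E'$. The fiber of $\Fl_{m,r}\to\Coh_r$ over $F$ is open in a vector bundle stack over a component of $\Bun_m$, so it is irreducible or empty. It is non-empty when $m$ is at least the length of the torsion of $F$. The following properties therefore descend from $\wBun_{P_{m,r}}$.

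\begin{enumerate}
\item[(i)] The sheaf $\I_r$ is universally locally acyclic with respect to $\Gamma_r\to\Bun_r$, by \cite[Theorem 5.1.5]{BG1}.
\item[(ii)] On the support of $\I_r$, the kernel and the cokernel of $F\to\E$ have the same support.
\item[(iii)] Fix the local isomorphism types of this kernel and cokernel, and order the points of their support. On the resulting stratum, the ordinary cohomology sheaves of $\I_r$ are constant, by Sect.~\ref{stalks}.
\end{enumerate}

\subsubsection{}
Put $\Gamma=\prod\Gamma_{n_i}$ and $\I=\boxtimes\,\I_{n_i}$. Let $\pi:\Gamma\to\Coh_M$ and $\rho:\Gamma\to\Bun_M$ be the projections. Define
$$\mathsf J(S)=\pi_!(\I\otimes\rho^*S)\{-\dim\Bun_M\}.$$
Then $j^*\mathsf J(S)=S$. By (i) and the properness of $\pi$, the functor $\mathsf J$ commutes with $\DD$. The proof of the next statement follows that of \cite[Theorem 2.3.4]{BG1}.

\begin{prop}\label{kernel}
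If $S$ is a good perverse sheaf, then $\mathsf J(S)=j_{!*}S$.
\end{prop}

\begin{proof}
The dual of a good sheaf is good. So it suffices to show that the $*$-restriction of $\mathsf J(S)$ to $\Coh_M-\Bun_M$ lies in $\Sh^{\le-1}$.

Stratify this complement by the local isomorphism types of the torsion subsheaves. Let $\mathcal C$ be the finite cover of a stratum obtained by ordering the $N\ge1$ points of the support of the torsion. Dividing by the torsion gives a smooth map
$$c:\mathcal C\to\Bun_M\times\mathring X^N,$$
which is a gerbe. Let $b$ be its relative dimension.

By (ii), the part of the support of $\I$ lying over $\mathcal C$ is a finite union of stacks
$$\mathcal C\times_{\Bun_M\times\mathring X^N}\mathcal H^{\overline\nu}.$$
Here $\mathcal H^{\overline\nu}$ is the stack of modifications of an $M$-bundle of exact types $\nu_1,\dots,\nu_N$ at the $N$ points. Let $d_{\overline\nu}$ be its relative dimension over $\Bun_M\times\mathring X^N$. Let $\mathring H^{\overline\nu}(S)$ be the complex on $\Bun_M\times\mathring X^N$ obtained from $S$ by $*$-pull-back and $!$-direct image along this correspondence, shifted by $[d_{\overline\nu}+N]$. Since $S$ is good,
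$$\mathring H^{\overline\nu}(S)\in\Sh^{\le0}$$
by \cite[Proposition 6.4.3]{BG1}.

The fiber product above has dimension $\dim\Bun_M+N+b+d_{\overline\nu}$. By (iii) and the definition of the intermediate extension, the restriction of $\I$ to it is an iterated extension of constant sheaves, each shifted by more than this dimension. Its contribution to $\mathsf J(S)|_{\mathcal C}$ is therefore an iterated extension of complexes
$$c^*\mathring H^{\overline\nu}(S)[b+i],\qquad i>0.$$
These lie in $\Sh^{\le-1}$, because $c^*[b]$ is t-exact.
\end{proof}

\subsection{Proof of Theorem \ref{laumon}}

By Proposition \ref{kernel}, it suffices to construct an isomorphism of functors $\Eis^L\circ\,\mathsf J\simeq\Eis$. Put $m_i=n_1+\dots+n_i$ and
$$M_i=GL(m_i)\times GL(n_{i+1})\times\dots\times GL(n_k),$$
so that $M_1=M$ and $M_k=G$.

By base change, $\Eis^L\circ\,\mathsf J$ is given by the correspondence $\Fl\times_{\Coh_M}\Gamma$, with the pull-back of $\I$ as its kernel. A point of this stack is a sequence of complexes $E_{i-1}\to E_i\to\E_i$ for $2\le i\le k$; here $\E_1=E_1$, because $E_1$ has no torsion. Thus
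$$\Fl\times_{\Coh_M}\Gamma=C_{m_{k-1},n_k}\times_{\Bun_{m_{k-1}}}\dots\times_{\Bun_{m_2}}C_{m_1,n_2}.$$
The kernel is the tensor product of the pull-backs of the sheaves $\I_{n_i}$. By Sect.~\ref{twostep}, the $i$-th factor is the direct image of the intersection cohomology sheaf of $\wBun_{P_{m_{i-1},n_i}}$. The shifts and twists agree, as one sees over $\Bun_P$. Base change and the projection formula now give
$$\Eis^L\circ\,\mathsf J\simeq\Eis^{M_k}_{M_{k-1}}\circ\dots\circ\Eis^{M_2}_{M_1}.$$
By Proposition \ref{trans}, the right-hand side is canonically isomorphic to $\Eis^G_M$. \qed

\end{document}
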